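\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coker}{coker}

\title{The Minimal Resolution Conjecture in dimension at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Musta\c t\u a's Minimal Resolution Conjecture on every smooth surface in $\PP^3$. We also prove it, for all sufficiently large numbers of points, on every smooth linearly normal variety $X\subset\PP^N$ of dimension at least two for which $\Omega_{\PP^N}|_X$ is slope stable. This includes all smooth complete intersections of dimension at least three, all linearly normal K3 surfaces, and all sufficiently high Veronese re-embeddings of any smooth variety of dimension at least two. The main tool for the second result is an interpolation theorem: in dimension at least two, evaluation at general points has maximal rank for every large twist of a slope stable sheaf.
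\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$. Let $X\subset\PP^N$ be a nondegenerate irreducible variety with Hilbert function $H_X$, and let $R=\CC[x_0,\dots,x_N]$. For a subscheme $Z$ put $b_{i,j}(Z)=\dim\operatorname{Tor}_i^R(R/I_Z,\CC)_{i+j}$. Let $\Gamma$ be a set of $\gamma$ general points of $X$, and define $m$ by
\[
H_X(m-1)\le\gamma<H_X(m).
\]
The Betti table of $\Gamma$ agrees with that of $X$ in rows $j\le m-2$ and vanishes in rows $j\ge m+1$. We say that the \emph{Minimal Resolution Conjecture (MRC) holds for $\gamma$ points on $X$} if the remaining two rows are as small as possible, that is,
\[
b_{i,m}(\Gamma)\cdot\bigl(b_{i+1,m-1}(\Gamma)-b_{i+1,m-1}(X)\bigr)=0\qquad\text{for all }i.
\]
Musta\c t\u a \cite{Mu}, extending Lorenzini's conjecture for $X=\PP^N$, proposed this for $m$ beyond the regularity of $X$, where $b_{i+1,m-1}(X)=0$. The conjecture determines all Betti numbers of $\Gamma$ from those of $X$.

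\subsection*{Previous results}
For curves much is known. Farkas, Musta\c t\u a and Popa \cite{FMP} proved MRC for canonical curves and gave counterexamples on curves of large degree. After work of Aprodu, Farkas and Ortega \cite{AFO}, Farkas and Larson \cite{FL} proved it for general curves of degree at least $2N$.

In higher dimension the known results concern particular varieties. For $X=\PP^N$, the case $N=3$ is due to Ballico and Geramita \cite{BG}, and Hirschowitz and Simpson \cite{HS} proved MRC for all $N$ and $\gamma\gg0$. There are counterexamples for small $\gamma$ \cite{EPSW}. MRC is known on smooth quadric surfaces \cite{GMR}, on cubic surfaces \cite{Cas,MP,MRP}, and for certain ranges of $\gamma$ on del Pezzo surfaces \cite{MRP}. Boij, Migliore, Mir\'o-Roig and Nagel \cite{BMMN} proved it on a \emph{general} quartic surface. They left open the surfaces of degree at least five, where their liaison method does not apply.

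\subsection*{New results}
Our first theorem settles the problem for smooth surfaces in $\PP^3$. Write $x_+=\max(x,0)$.

\begin{mainthm}\label{A}
Let $S\subset\PP^3$ be any smooth surface of degree $d\ge3$. Then MRC holds for $\gamma$ points on $S$ for every $\gamma\ge4$. In particular, if $m\ge d$, the minimal free resolution of $I_\Gamma$ is
\[
0\to\begin{matrix}R(-m-3)^{\gamma-H_S(m-1)}\\ \oplus\\ R(-m-2)^{(v_2-3\gamma)_+}\end{matrix}
\to\begin{matrix}R(-m-2)^{(3\gamma-v_2)_+}\\ \oplus\\ R(-m-1)^{(v_1-3\gamma)_+}\end{matrix}
\to\begin{matrix}R(-m-1)^{(3\gamma-v_1)_+}\\ \oplus\\ R(-m)^{H_S(m)-\gamma}\oplus R(-d)\end{matrix}
\to I_\Gamma\to0,
\]
where $v_1=4H_S(m)-H_S(m+1)$ and $v_2=4H_S(m-1)-H_S(m-2)$.
\end{mainthm}

The second theorem concerns varieties of any dimension and codimension. Throughout, (semi)stable means slope (semi)stable with respect to $H=c_1(\OO_X(1))$. Let
\[
M=\Omega_{\PP^N}(1)|_X=\ker\bigl(R_1\otimes\OO_X\to\OO_X(1)\bigr).
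\]
Say that $X$ is \emph{of symplectic type} if $N\ge4$ and $M$ carries an everywhere nondegenerate alternating form with values in a line bundle.

\begin{mainthm}\label{B}
Let $X\subset\PP^N$ be smooth and nondegenerate, of dimension at least two.
\begin{enumerate}
\item If $M$ is stable, then MRC holds on $X$ for all $\gamma\gg0$, unless $X$ is of symplectic type and $\deg X>4$.
\item If $X$ is of symplectic type, then $X$ is a surface and is not linearly normal. If moreover $\deg X>4$, then MRC fails for infinitely many $\gamma$.
\item If $M$ is not semistable, then MRC fails for infinitely many $\gamma$.
\end{enumerate}
\end{mainthm}

Part (3) is elementary and explains the hypothesis of (1). The exception in (1) does occur (Example~\ref{ex}).

\begin{corollary}\label{cor}
MRC holds for all $\gamma\gg0$ on the following smooth varieties of dimension at least two:
\begin{enumerate}
\item every $X$ with $\Pic X=\mathbb Z\cdot\OO_X(1)$, for instance every complete intersection of dimension at least three and every Grassmannian;
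\item any $X$ embedded by the complete system $|L^{\otimes e}|$, with $L$ very ample and $e\gg0$;
\item every linearly normal K3 surface.
\end{enumerate}
\end{corollary}

The case $X=\PP^N$ of (1) is the theorem of Hirschowitz and Simpson, which we do not use. The analogue of (2) for curves is false \cite{FMP}.

Theorem~\ref{B} rests on a general result about stable sheaves. Let $E$ be a torsion-free sheaf on $X$. We say that $V\subset H^0(E)$ \emph{interpolates} if, for every $\gamma$ and a general set $\Gamma$ of $\gamma$ points, the map $V\to E|_\Gamma$ is injective or surjective. We say that $E$ interpolates if $H^0(E)$ does.

\begin{mainthm}\label{C}
Let $X$ be a smooth projective variety of dimension at least two, $\OO_X(1)$ an ample line bundle, and $E$ a stable torsion-free sheaf. Then $E(m)$ interpolates for all $m\gg0$.
\end{mainthm}

On curves this fails for Raynaud's stable bundles without a theta divisor. The thresholds in Theorems~\ref{B} and~\ref{C} are not effective, and Theorem~\ref{B} does not decide the case of strictly semistable $M$.

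\subsection*{Methods}
We first show that Raynaud's phenomenon disappears on suitable curves of high degree in a surface (\S\ref{s:theta}). This combines Popa's effective form of Faltings' semistability criterion \cite{Po} with spectral curves \cite{BNR} and a degeneration to the normal cone as in \cite{DEL}. To prove Theorem~\ref{C} (\S\ref{s:C}) we specialize points to divisors, as in Hirschowitz's m\'ethode d'Horace \cite{HS}. This shows that the defect of the evaluation map is eventually constant. A first-order deformation then shows that a nonzero constant defect contradicts stability. In \S\ref{s:B} we pass from $M$ to its exterior powers by a holonomy argument in the spirit of \cite{BK}.

The proof of Theorem~\ref{A} (\S\S\ref{s:three}--\ref{s:A}) is independent of \S\S\ref{s:theta}--\ref{s:B}. A stationarity argument, of a kind used for secant varieties \cite{BC}, shows that a failure of interpolation in rank three produces a family of pairwise incident planes in $\PP^5$. Morin classified such families, and we exclude each of them.

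\section{Betti numbers and evaluation maps}\label{s:koszul}

We recall the standard reduction to interpolation (compare \cite{Mu,FMP}). Let $A=R/I_X$, and let $V_{i,m}$ be the image of the Koszul differential $\wedge^{i+1}R_1\otimes A_{m-1}\to\wedge^iR_1\otimes A_m$. It is a subspace of $H^0(\wedge^iM(m))$. By Serre vanishing it is the whole space for $m\gg0$.

\begin{lemma}\label{koszul}
Let $\ev:V_{i,m}\to\wedge^iM(m)|_\Gamma$ be the evaluation map. Then
\[
b_{i,m}(\Gamma)=\dim\coker\ev,\qquad b_{i+1,m-1}(\Gamma)=b_{i+1,m-1}(X)+\dim\ker\ev .
\]
Thus MRC holds for $\gamma$ points if and only if $\ev$ has maximal rank for every $i$.
\end{lemma}

\begin{proof}
Let $B=R/I_\Gamma$. Since $\Gamma$ is general, $B_j=A_j$ for $j\le m-1$ and $B_j=H^0(\OO_\Gamma(j))$ for $j\ge m$. In the Koszul complex
\[
\wedge^{i+2}R_1\otimes A_{m-2}\to\wedge^{i+1}R_1\otimes A_{m-1}\to\wedge^iR_1\otimes B_m\to\wedge^{i-1}R_1\otimes B_{m+1}
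\]
of $B$, the last map has kernel $\wedge^iM(m)|_\Gamma$. The middle map is the surjection onto $V_{i,m}$ followed by $\ev$. Taking homology gives both formulas.
\end{proof}

We will use three elementary facts. In rank one, every space of sections interpolates. In rank $r$, it suffices to check maximal rank for $\lfloor\dim V/r\rfloor$ and $\lceil\dim V/r\rceil$ points. Finally,
\begin{equation}\label{nosec}
H^0(\wedge^iM)=0\qquad(i\ge1),
\end{equation}
since a section is an element of $\wedge^iR_1$ killed by contraction with every point of $X$, and $X$ spans $\PP^N$.

\section{Theta divisors on curves in a surface}\label{s:theta}

We use the following known results.
\begin{itemize}
\item \emph{Mehta--Ramanathan} \cite[\S7.2]{HL}. If $E$ is stable on a smooth $X$ of dimension at least two, then $E|_Y$ is stable for all large and sufficiently divisible $a$ and general $Y\in|aH|$.
\item \emph{Popa} \cite[Theorem 4.1]{Po}; see \cite[\S2]{He} for this formulation. If $E$ is a semistable bundle of rank $\rho$ and degree $0$ on a smooth curve of genus $g\ge2$, there is a bundle $F$ of rank $\lceil(\rho+1)^2/4\rceil$ with $H^*(E\otimes F)=0$. It matters that this rank is independent of $g$.
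\item \emph{Clifford's theorem} \cite[Theorem 2.1]{BGN}. A semistable bundle $G$ on a curve, of slope $0\le\mu\le2g-2$, satisfies $h^0(G)\le(\mu/2+1)\rk G$.
\item Tensor products of semistable bundles are semistable \cite[\S3.1]{HL}.
\end{itemize}

\begin{proposition}\label{theta}
Let $E_1,\dots,E_l$ be stable torsion-free sheaves on a smooth polarized surface $X$, and let $b\ge1$. There are a multiple $a$ of $b$, a smooth curve $Y\in|aH|$ along which all $E_i$ are locally free, and line bundles $\xi_i$ on $Y$, such that $H^*(E_i|_Y\otimes\xi_i)=0$ for all $i$.
\end{proposition}

\begin{proof}
Repeating a sheaf if necessary, assume $\rho=\sum\rk E_i\ge2$. Put $\ell=\lceil(\rho+1)^2/4\rceil$. Let $c$ be a large and sufficiently divisible multiple of $b$, and let $C=\{f=0\}\in|cH|$ be general. The $E_i$ are locally free along $C$, and the $E_i|_C$ are stable of integral slope. Choose line bundles $\eta_i$ so that each $E_i|_C\otimes\eta_i$ has degree $0$. Popa's theorem, applied to the direct sum, gives $F$ of rank $\ell$ with
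\[
H^*(E_i|_C\otimes\eta_i\otimes F)=0\qquad\text{for all }i.
\]
The bundle $F$ is semistable, because a destabilizing subbundle would produce sections by Riemann--Roch.

\emph{Step 1: a Higgs field on $F$.} The bundle $G_0=\mathcal End_0(F)\otimes\OO_C(c)$ of twisted traceless endomorphisms is semistable, of rank $\ell^2-1$ and slope $\alpha=c^2H^2$. By adjunction $g(C)=\alpha/2+O(c)$, so Riemann--Roch gives
\[
h^0(G_0)\ge(\ell^2-1)(\alpha/2-O(c)).
\]
Let $G\subset G_0$ be the subsheaf generated by global sections. Its Harder--Narasimhan slopes lie in $[0,\alpha]$. Apply Clifford's theorem to the graded pieces, or Riemann--Roch to those of slope above $2g-2$. This gives
\[
h^0(G_0)=h^0(G)\le(\rk G)(\alpha/2+O(c)).
\]
The implied constants and $\ell$ do not depend on $c$. Hence $\rk G=\ell^2-1$ for $c\gg0$. So there is a traceless $\phi:F\to F(c)$ with distinct eigenvalues at a general point of $C$.

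\emph{Step 2: the spectral curve.} Let $y^\ell+g_2y^{\ell-2}+\dots+g_\ell$ be the characteristic polynomial of $\phi$, with $g_j\in H^0(\OO_C(jc))$. It defines a reduced curve $C'$ in the total space $\Sigma$ of $\OO_C(c)$, with a finite map $\pi:C'\to C$. By Cayley--Hamilton, $F=\pi_*\mathcal L$ for a torsion-free sheaf $\mathcal L$ on $C'$, which has rank one on each component. Thus $H^*(\pi^*(E_i\otimes\eta_i)\otimes\mathcal L)=0$.

The sheaf $\mathcal L$ is a flat limit of line bundles, by the following argument from \cite{AIK}. Up to twisting by a line bundle, $\mathcal L$ is the ideal of a subscheme of $C'$ of some finite length $e$. The scheme $\operatorname{Hilb}^e(C')$ is locally cut out by $e$ equations in the smooth $2e$-fold $\operatorname{Hilb}^e(\Sigma)$, so its components have dimension at least $e$. Subschemes of $\Sigma$ of length $j$ supported at a given point form a family of dimension $j-1$ (Brian\c con, Iarrobino). So the general point of each component consists of $e$ distinct smooth points of $C'$, and its ideal is invertible.

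By semicontinuity there are line bundles $\xi_i'$ on $C'$ with $H^*(\pi^*E_i\otimes\xi_i')=0$.

\emph{Step 3: deforming $C'$ into $X$.} Since $H^1(\OO_X((j-1)c))=0$ for $j\ge2$, each $g_j$ lifts to $X$. In the total space of $\OO_X(c)$, with tautological section $y$, consider the curves
\[
C'_\tau:\qquad f=\tau y,\qquad y^\ell+g_2y^{\ell-2}+\dots+g_\ell=0 .
\]
For $\tau$ near $0$ these are complete intersections, finite over $X$, so they form a flat projective family. We have $C'_0=C'$. For $\tau\ne0$, the curve $C'_\tau$ maps isomorphically onto
\[
\{f^\ell+\tau^2g_2f^{\ell-2}+\dots+\tau^\ell g_\ell=0\}\in|\ell cH|.
\]
A line bundle on a reduced projective curve is given by a divisor supported at smooth points, so it extends to nearby fibres of any flat family. By semicontinuity, the required line bundles exist on $C'_\tau$ for small $\tau\ne0$. For the same reason they exist on all members of $|\ell cH|$ near this reduced curve, and these include smooth curves. Take $a=\ell c$.
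\end{proof}

\section{Proof of Theorem \ref{C}}\label{s:C}

We use induction on $n=\dim X\ge2$. All points are taken where the sheaves in question are locally free. A finite set $Z$ is \emph{independent for $E$} if $H^0(E)\to E|_Z$ is surjective. Let $P_E(m)=\chi(E(m))$ and
\[
t_E(a,m)=\frac{P_E(m+a)-P_E(m)}{\rk E}.
\]
Call $a$ \emph{good for $E$} if $aH$ is very ample and the following holds for all $m\gg0$: the number $t_E(a,m)$ is an integer, and $t_E(a,m)$ general points on a general $Y\in|aH|$ are independent for $E(m+a)$. The smooth divisors $Y$ together with such tuples of points form an irreducible variety, and independence is an open condition. So for each $m$ one example suffices.

\begin{lemma}\label{good}
Given stable sheaves $E_1,\dots,E_l$ on $X$ and $b\ge1$, some multiple of $b$ is good for all $E_i$.
\end{lemma}

\begin{proof}
We may assume $bH$ is very ample. For fixed $Y\in|aH|$ and $m\gg0$, the map $H^0(E_i(m+a))\to H^0(E_i(m+a)|_Y)$ is surjective, and its target has dimension $\rk E_i\cdot t_{E_i}(a,m)$.

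If $n=2$, take $a,Y,\xi_i$ from Proposition~\ref{theta}. For $m\gg0$ there is a reduced divisor $T$ on $Y$ with $\OO_Y(m+a)(-T)\cong\xi_i$. Then $H^0(E_i(m+a)|_Y)\to E_i(m+a)|_T$ is bijective.

If $n\ge3$, take a large and sufficiently divisible multiple $a$ of $b$. Then $t_{E_i}(a,m)$ is an integer, because $n!\,P_{E_i}$ has integer coefficients. For general $Y$ the sheaves $E_i|_Y$ are stable, and we apply Theorem~\ref{C} on $Y$.
\end{proof}

Let $E$ be stable of rank $r\ge2$, and write $P=P_E$. We only consider $m$ so large that $h^0(E(m'))=P(m')$ for all $m'\ge m$.

\begin{lemma}\label{layer}
Let $Y=\{f=0\}\in|aH|$, and let $T\subset Y$ be a set of $t_E(a,m)$ points independent for $E(m+a)$. For every finite set $Z$ disjoint from $Y$,
\[
H^0(E(m+a)\otimes I_{Z\cup T})=f\cdot H^0(E(m)\otimes I_Z).
\]
\end{lemma}

\begin{proof}
The space $H^0(E(m+a)\otimes I_T)$ has dimension $P(m)$ and contains $fH^0(E(m))$, so the two are equal. Now use that $f$ has no zero on $Z$.
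\end{proof}

\subsection*{Step 1: the defect stabilizes}
Fix $a_0$ good for $E$, and let $m\gg0$ run through one residue class modulo $a_0$. Then $P(m)$ is constant modulo $r$. Fix $\iota\equiv P(m)\pmod r$ with $|\iota|<r$, and put $\gamma(m)=(P(m)-\iota)/r$. Let $\kappa(m)$ be the minimum of $h^0(E(m)\otimes I_Z)$ over sets $Z$ of $\gamma(m)$ points. There are finitely many choices of residue class and of $\iota$, so it suffices to prove that $\kappa(m)=\iota_+$ for $m\gg0$.

By Lemma~\ref{layer}, $\kappa(m+a_0)\le\kappa(m)$. Hence $\kappa(m)$ equals a constant $\kappa$ for all $m\ge m_1$ in the class, with $m_1$ itself large and in the class. Suppose that $\kappa>\iota_+$. The evaluation maps then have both a nonzero kernel and a nonzero cokernel.

\subsection*{Step 2: a fixed quotient}
Take a general set $Z_0$ of $\gamma(m_1)$ points and $0\ne s_0\in H^0(E(m_1)\otimes I_{Z_0})$. Let $L\subset E$ be the saturated rank one subsheaf with $s_0\in H^0(L(m_1))$, and let $Q=E/L$. Refining its Harder--Narasimhan filtration, we filter $Q$ with stable torsion-free factors $Q_1,\dots,Q_l$. Since $E$ is stable, $\mu(Q_i)>\mu(E)$ for all $i$.

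By Lemma~\ref{good}, choose a multiple $a$ of $a_0$ that is good for $E,Q_1,\dots,Q_l$, and so large that $Z_0$ is independent for $E(m_1+a)$.

Define $Z_j=Z_{j-1}\cup T_j$, where $T_j$ consists of $t_E(a_0,m_1+(j-1)a_0)$ general points on a general divisor $\{f_j=0\}\in|a_0H|$. For $m=m_1+ja_0$, the set $Z_j$ has $\gamma(m)$ points, and:
\begin{enumerate}
\item[(i)] $H^0(E(m)\otimes I_{Z_j})$ has dimension $\kappa$ and contains $s=f_1\cdots f_js_0\in H^0(L(m))$;
\item[(ii)] $Z_j$ is independent for $E(m+a)$.
\end{enumerate}
Property (i) follows from Lemma~\ref{layer}. We prove (ii) by induction on $j$. The set $T_j$ is independent for $E(m)$, hence for $E(m+a)$. The sections in $f_jH^0(E(m-a_0+a))$ vanish on $T_j$ and, by induction, take arbitrary values on $Z_{j-1}$. This proves (ii).

By Riemann--Roch, $t_{Q_i}(a,m)-t_E(a,m)$ is a polynomial in $m$ with leading term
\[
a\,(\mu(Q_i)-\mu(E))\,\frac{m^{n-2}}{(n-2)!},
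\]
which is positive. Fix $j\gg0$, and write $Z=Z_j$, $t=t_E(a,m)$ and $V=H^0(E(m+a))$. The integers $t_{Q_i}(a,m)$ are then at least $t+1$.

Let $Y=\{f=0\}\in|aH|$ be general, and let $T^+$ be a set of $t+1$ general points of $Y$. Then $T^+$ is independent for every $Q_i(m+a)$. The filtration $L\subset\dots\subset E$ does not depend on $j$, so Serre vanishing for its terms shows that
\begin{equation}\label{surj}
V\to Q(m+a)|_{T^+}\quad\text{is surjective.}
\end{equation}

\subsection*{Step 3: moving one point}
The map $V\to E(m+a)|_Z$ is surjective by (ii). Its restriction to $V'=fH^0(E(m))$ is not surjective, by (i) and $\kappa>\iota$. So there is a linear form $\Phi\ne0$ on $V$ that kills $V'$ and factors through evaluation at $Z$.

Let $T\subset T^+$ be any subset of $t$ points. Since $a$ is good for $E$, evaluation identifies $V/V'$ with $E(m+a)|_T$. Hence
\[
\Phi(\sigma)=\sum_{p\in T}\lambda_p(\sigma(p))\qquad(\sigma\in V)
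\]
for certain linear forms $\lambda_p$ on the fibres $E(m+a)|_p$. We claim that $\lambda_p$ kills the fibre of $L(m+a)$, which is spanned by $s(p)$.

By Lemma~\ref{layer}, the sections in $V$ vanishing on $Z\cup T$ form a space of dimension $\kappa=\kappa(m+a)$. This is the minimum possible value, so the kernels of evaluation form a vector bundle near the configuration $Z\cup T$. Move $p$ along an analytic arc $p(\tau)$ transverse to $Y$, keeping the other points fixed. Then $fs$ extends to a family
\[
\sigma_\tau=fs+\tau\sigma_1+\cdots
\]
of elements of $V$ vanishing on $Z\cup(T\setminus\{p\})\cup\{p(\tau)\}$. Differentiating at $\tau=0$, we find that $\sigma_1$ vanishes on $Z\cup(T\setminus\{p\})$ and that
\[
\sigma_1(p)=-df(p'(0))\,s(p),\qquad df(p'(0))\ne0 .
\]
Since $\sigma_1$ vanishes on $Z$, we get $0=\Phi(\sigma_1)=\lambda_p(\sigma_1(p))$. This proves the claim.

Let $W_p\subset V^*$ be the image of the dual of $Q(m+a)|_p$. We have shown that $\Phi\in\sum_{p\in T}W_p$ for every $T$ obtained by omitting one point of $T^+$. By \eqref{surj}, the sum $\sum_{p\in T^+}W_p$ is direct. So every component of $\Phi$ is zero, contradicting $\Phi\ne0$. Theorem~\ref{C} is proved. \qed

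\section{Proof of Theorem \ref{B}}\label{s:B}

Let $X\subset\PP^N$ be smooth and nondegenerate, of dimension $n\ge2$. If $X$ is of symplectic type, write $N=2k$ and write the form as $\wedge^2M\to\Lambda^{-1}$. The Pfaffian and the inverse form give
\begin{equation}\label{split}
\Lambda^{\otimes k}\cong\OO_X(1),\qquad\wedge^2M=\Lambda^{-1}\oplus\wedge_0^2M .
\end{equation}

\begin{proposition}\label{wedge}
Suppose $M$ is stable. Then either $\wedge^iM$ is stable for all $0\le i\le N$, or $X$ is of symplectic type and $\wedge_0^2M$ is stable.
\end{proposition}

\begin{proof}
By the Donaldson--Uhlenbeck--Yau theorem \cite{UY}, $M$ has a Hermite--Einstein metric, and this induces one on each $\wedge^iM$. A Hermite--Einstein bundle is polystable and its holomorphic endomorphisms are parallel \cite{Ko}. In particular $\End(\wedge^iM)$ is closed under adjoints.

Fix a general point $x\in X$, and define
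\[
G=\{g\in GL(M_x):\ \wedge^ig\text{ commutes with }\theta_x\text{ for all }i\text{ and all }\theta\in\End(\wedge^iM)\}.
\]
This algebraic group is closed under adjoints, hence reductive. It contains the holonomy group of $M$. We show that its identity component $G^0$ acts transitively on the lines of $M_x$.

The fibre $M_x$ is the space of linear forms vanishing at $x$. For general $\alpha\in M_x$, the section $X\cap\{\alpha=0\}$ is smooth and irreducible, and it spans the hyperplane $\{\alpha=0\}$. Choose in it an irreducible curve through $x$ that still spans this hyperplane, and let $\nu:C\to X$ be the normalization of that curve.

The bundle $\nu^*M$ is a subbundle of the trivial bundle $R_1\otimes\OO_C$. So its subbundles have degree at most $0$, with equality only for constant subbundles. The constant sections of $\nu^*M$ are the linear forms vanishing on $\nu(C)$, that is, the multiples of $\alpha$. Therefore the maximal destabilizing subbundle of $\nu^*M$ is $\OO_C\cdot\alpha$.

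Restrict the Harder--Narasimhan filtration of $\nu^*M$ to a point over $x$, and split the resulting filtration of $M_x$ orthogonally. Let $h\in\End(M_x)$ act on each summand by the corresponding slope. Then $h$ is Hermitian, its eigenvalues are rational, and its top eigenspace is $\CC\alpha$.

Let $h$ act on $\wedge^iM_x$ as a derivation. Tensor products of semistable bundles are semistable, so the filtration of $\wedge^iM_x$ by eigenvalues of $h$ is the fibre of the Harder--Narasimhan filtration of $\nu^*\wedge^iM$. For $\theta\in\End(\wedge^iM)$, both $\theta_x$ and its adjoint preserve this filtration. Hence $\theta_x$ preserves its orthogonal splitting, and so commutes with $h$. Thus $h\in\operatorname{Lie}G$, and a positive multiple of $h$ generates a one-parameter subgroup of $G^0$.

Fix a decomposition of $M_x$ into irreducible $G^0$-modules. The one-dimensional eigenspace $\CC\alpha$ lies in one of the summands. As $\alpha$ is general, $M_x$ is irreducible. Moreover $\CC\alpha$ is fixed by the parabolic subgroup attached to $h$, so its orbit in $\PP(M_x)$ is closed. The projectivization of an irreducible module has a unique closed orbit. This orbit contains a general point, so it is all of $\PP(M_x)$.

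A connected reductive subgroup of $GL_N$ acting transitively on $\PP^{N-1}$ has derived group $SL_N$ or $Sp_N$ (see \cite{De}). In the first case $\wedge^iM_x$ is irreducible. Then every $\theta_x$ is a scalar, and so is $\theta$, being parallel. Thus $\wedge^iM$ is simple and polystable, hence stable.

In the second case we may assume $N\ge4$. The group $G$ normalizes $Sp_N$, so it preserves the line spanned by the symplectic form. Parallel transport extends this line to a holomorphic line subbundle of $\wedge^2M^*$ spanned everywhere by nondegenerate forms. So $X$ is of symplectic type. Since $\wedge_0^2M_x$ is irreducible under $Sp_N$, the bundle $\wedge_0^2M$ is stable as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Put $p_F(m)=\chi(F(m))/\rk F$. Since $\mu(\wedge^iM)=-iH^n/N$, Riemann--Roch shows that for $0<i<N$
\begin{equation}\label{range}
p_{\wedge^iM}(m)-H_X(m-1)\to\infty,\qquad H_X(m)-p_{\wedge^iM}(m)\to\infty .
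\end{equation}

(3) Let $F\subset M$ have $\mu(F)>\mu(M)$. For $m\gg0$ take $\gamma=\lfloor p_M(m)\rfloor+1$. Evaluation on $H^0(M(m))$ is not surjective. It is not injective either, since $p_F(m)>\gamma$. By \eqref{range} and Lemma~\ref{koszul}, MRC fails for $\gamma$ points.

(2) We have $M^*\cong M\otimes\Lambda$ and $c_1(\Lambda)=2H/N$. So the class $\ch(M)e^{H/N}=(N+1-e^H)e^{H/N}$ has no terms of odd degree. Its term of degree three is
\[
\frac{(N+1)-(N+1)^3}{6N^3}\,H^3 .
\]
Hence $H^3=0$ and $n=2$.

By \eqref{split}, $\Lambda$ is ample and is a quotient of the globally generated bundle $\wedge^2M^*$. So it has three algebraically independent sections. As $k\ge2$, we get $h^0(\OO_X(1))\ge\binom{k+2}2>2k+1$. Thus $X$ is not linearly normal.

From $\ch(\wedge^2M)=\binom{N+1}2-(N+1)e^H+e^{2H}$ we get $\ch_2(\wedge^2M)=(3-2k)k^2\Lambda^2/2$. The two summands in \eqref{split} have the same $c_1/\rk$, and $\rk\wedge^2_0M=2k^2-k-1$. Riemann--Roch now gives
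\begin{equation}\label{gap}
p_{\wedge_0^2M}(m)=p_{\Lambda^{-1}}(m)-k\Lambda^2/2 .
\end{equation}
If $\deg X=k^2\Lambda^2>4$, then $k\Lambda^2>2$. For $m\gg0$ take $\gamma=p_{\Lambda^{-1}}(m)-1$. Evaluation has a kernel on the first summand of $\wedge^2M(m)$ and a cokernel on the second. By \eqref{range} and Lemma~\ref{koszul}, MRC fails.

(1) If all $\wedge^iM$ are stable, apply Theorem~\ref{C} and Lemma~\ref{koszul}. By Proposition~\ref{wedge}, the only other case to consider is symplectic type with $\deg X\le4$. Then $k=2$ and $\Lambda^2=1$. The bundles $M$, $\wedge^3M\cong M^*(-1)$ and $\wedge_0^2M$ are stable, so their large twists interpolate. By \eqref{gap}, evaluation is surjective on both summands of $\wedge^2M(m)$ if $\gamma<p_{\Lambda^{-1}}(m)$, and injective on both otherwise. So $\wedge^2M(m)$ interpolates as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) We may replace $\PP^N$ by the span of $X$. Let $F\subset M$ have rank $0<\rho<N$ and determinant $\OO_X(c)$. By \eqref{nosec} we have $c\le-1$, so $c/\rho<-1/N$. Thus $M$ is stable. By \eqref{split}, $X$ is not of symplectic type.

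In (2) and (3), $X$ is linearly normal. The bundle $M$ is stable by Ein--Lazarsfeld--Mustopa \cite{ELM} and Rekuski \cite{Re} in case (2), and by Camere \cite{Cam} in case (3).
\end{proof}

\begin{example}\label{ex}
A general skew $7\times7$ matrix of linear forms on $\PP^2$ has rank $6$ everywhere. Its kernel defines a map $\PP^2\to\PP^6$, given by seven linearly independent cubic Pfaffians. If this map were not an embedding, a pencil of the matrices would kill a common vector. That imposes $12$ conditions, while the pencil and the vector have only $2+6$ parameters. So the image $X$ is a smooth surface of degree $9$. It is of symplectic type with $\Lambda=\OO_{\PP^2}(1)$, so MRC fails on $X$ infinitely often.

Nevertheless $M$ is stable. Since $H^0(M^*)=R_1^*$, an endomorphism of $M^*$ comes from an endomorphism of $R_1^*$ with every point of $X$ as an eigenvector, so it is scalar. Hence $H^0(\wedge^2M\otimes\Lambda)\subset\End M$ is spanned by a nondegenerate form. Contractions of a trivector are degenerate, so $H^0(\wedge^3M\otimes\Lambda)=0$. Suppose $F\subset M$ is a proper nonzero saturated subsheaf with $\mu(F)\ge\mu(M)$. Replacing $F$ by $F^\perp$ if necessary, we may assume $\rho=\rk F\le3$. Then $\det F$ gives a nonzero section of $M$ if $\rho=1$, and a nonzero decomposable section of $\wedge^\rho M\otimes\Lambda$ if $\rho=2,3$. Neither exists.
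\end{example}

\section{An interpolation criterion in rank three}\label{s:three}

We use Morin's classification of families of pairwise incident planes in $\PP^5$ (\cite{Mo}; see also \cite{OG}). Let $\dim W=6$, and consider an irreducible family of $3$-dimensional subspaces $W_x\subset W$, any two of which meet nontrivially. Then one of the following holds.
\begin{enumerate}
\item[(M1)] All $W_x$ contain a common nonzero vector.
\item[(M2)] All $W_x$ lie in a common hyperplane $W'$.
\item[(M3)] There is a $3$-dimensional subspace $W'$ with $\dim(W'\cap W_x)\ge2$ for all $x$.
\item[(M4)] $W=S^2U^*$ with $\dim U=3$, and $W_x=S^2(\varphi(x)^\perp)$.
\item[(M5)] $W=\wedge^2U^*$ with $\dim U=4$, and $W_x=\wedge^2(\varphi(x)^\perp)$.
\item[(M6)] $W=S^2U$ with $\dim U=3$, and $W_x=\varphi(x)\cdot U$.
\end{enumerate}
Here $\varphi(x)\in\PP(U)$ is a line in $U$. The last three cases are the planes of the conics on a Veronese surface, one ruling of a smooth quadric, and the tangent planes of a Veronese surface.

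We write line bundles on a surface additively.

\begin{proposition}\label{three}
Let $S\subset\PP^3$ be a smooth surface of degree at least two, $E$ a vector bundle of rank three on $S$, and $V\subset H^0(E)$ a subspace of dimension $v$. Assume:
\begin{enumerate}
\item[(a)] $h^0(L)<v/3+1$ for every line bundle $L$ with a nonzero map to $E$;
\item[(b)] the image of $V$ in the sections of any torsion-free rank one quotient of $E$ has dimension greater than $v/3-1$.
\end{enumerate}
If $v=3k$ with $k$ an integer, assume also:
\begin{enumerate}
\item[(c)] for a general plane section $C$, every element of $V$ vanishing at $k$ general points of $C$ vanishes on $C$;
\item[(d)] there is no decomposition $\det E=2D+B$ with $h^0(D)\ge k+2$ and $h^0(B)\ge k-1$.
\end{enumerate}
Then $V$ interpolates.
\end{proposition}

\begin{proof}
\emph{Conventions on generic points.} Since $H^1(\OO_S)=0$, the group $\Pic S$ is countable. Choose a countable algebraically closed field $K\subset\CC$ over which $S$, $E$, $V$ and all line bundles on $S$ are defined. A tuple in $S^j$ is \emph{generic} if it lies in no proper closed subset defined over $K$. This does not depend on the ordering, so we speak of generic sets. We use three principles.
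\begin{itemize}
\item \emph{Symmetry.} The group $\operatorname{Aut}(\CC/K)$ is transitive on generic $j$-tuples. So an algebraic property of one generic tuple holds for all of them, including its permutations.
\item \emph{Constancy.} Suppose an object is attached to each generic set of size $j$, and is unchanged when one point is replaced. Then it is constant. Indeed, given two generic sets, choose a third that is generic with respect to both, and exchange points one at a time.
\item \emph{Counting.} If $Z$ is generic and $D$ is a line bundle with $h^0(D\otimes I_Z)>0$, then $h^0(D)=|Z|+h^0(D\otimes I_Z)$.
\end{itemize}

\emph{Step 1: the only possible failure.} Let $V(Z)\subset V$ be the space of sections vanishing on $Z$. Let $F(Z)\subset E$ be the saturation of the subsheaf they generate. For $Z$ generic of size $j$, put $r_j=\rk F(Z)$. One more generic point imposes exactly $r_j$ conditions on $V(Z)$. So $r_0\ge r_1\ge\cdots$ and $v=\sum r_j$.

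Let $a$ be the least index with $r_a<3$. If $r_{a+1}=0$, then $V$ interpolates. Assume from now on that $r_{a+1}>0$. We claim:
\begin{equation}\label{moving}
\text{if $j\ge a$ and $r_j>0$, then $F(Z)$ is not constant on generic sets of size $j$.}
\end{equation}

Suppose first that $F(Z)=F$ is constant of rank two. Then $r_a=2$, we have $F(Z)=F$ already for $|Z|=a$, and $v\ge3a+3$. Put $V_F=V\cap H^0(F)$. For $|Z|=a$, the space $V_F(Z)=V(Z)$ has dimension $v-3a$ and generates $F$ generically. So each of $a$ very general points imposes two conditions on $V_F$, and $\dim V_F=v-a$. The image of $V$ in $H^0(E/F)$ then has dimension $a\le v/3-1$, contrary to (b).

Suppose next that $F(Z)=L$ is constant of rank one. It is a line bundle, being saturated in a vector bundle on a smooth surface. Let $l\ge a+1$ be the last index with $r_l>0$. Then $r_{l-1}\le2$ and $r_l=1$, so $v\le3l$. A nonzero section of $L$ vanishes at $l$ generic points, so $h^0(L)\ge l+1$, contrary to (a). This proves \eqref{moving}.

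If $r_j=r_{j+1}$, then $F(Z\cup\{p\})=F(Z)$ for $|Z|=j$. By constancy, $F$ is then constant on sets of size $j+1$. So \eqref{moving} forces
\[
(r_a,r_{a+1},r_{a+2})=(2,1,0).
\]
Therefore $v=3k$ with $k=a+1$. Also $k\ge2$, by \eqref{moving} with $j=a$.

For generic $Z$ of size $k$, the space $V(Z)$ is spanned by one section $s_Z$. We note that
\begin{equation}\label{isolated}
\text{$s_Z$ does not vanish along any curve through a point of $Z$.}
\end{equation}
Otherwise, by symmetry, the divisorial part $D$ of its zero scheme contains all of $Z$. Then $h^0(D)\ge k+1$, and $s_Z$ gives a nonzero map $\OO_S(D)\to E$. This contradicts (a).

For generic $Y$ of size $k-1$ we have $\dim V(Y)=3$. There is a rational map
\[
\psi_Y:S\dashrightarrow\PP(V(Y)),\qquad q\mapsto[s_{Y\cup\{q\}}].
\]
Let $\mathfrak n(Y)$ be the linear system without fixed components that defines $\psi_Y$. It depends only on the set $Y$.

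\emph{Step 2: incident planes.} Fix a generic set $Z'$ of size $k-2$, and let $W=V(Z')$. Then $\dim W=6$, and $W$ generates $E$ on a dense open set $S^\circ$. For $x\in S^\circ$, the space $W_x=V(Z'\cup\{x\})$ has dimension three. Let $p,q$ be very general, and put
\[
Y=Z'\cup\{p\},\qquad Z=Z'\cup\{p,q\}.
\]
Then $W_p\cap W_q=\CC s_Z$. Incidence is a closed condition, so any two of the $W_x$ meet, and Morin's theorem applies.

In case (M1), a nonzero section vanishes on $S^\circ$, which is absurd. In case (M2), $W'$ generates a subsheaf of rank two, whose saturation is $F(Y)$. So $F(Y)$ is independent of $p$. In case (M3), $W'$ generates a subsheaf of rank one, and $W'\cap W_p\cap W_q\ne0$. So $s_Z\in W'$, and $F(Z)$ is independent of $q$. By symmetry and constancy, both cases contradict \eqref{moving}.

In the other three cases we obtain a morphism $\varphi:S^\circ\to\PP(U)$. The section $s_Z$ vanishes on the fibre of $\varphi$ through $q$. By \eqref{isolated}, $\varphi$ is generically finite onto its image.

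In cases (M4) and (M5), $s_Z$ vanishes on the preimage of the line joining $\varphi(p)$ and $\varphi(q)$. If the image of $\varphi$ lies in a plane, this preimage contains a curve through $q$, contradicting \eqref{isolated}. This excludes (M4). It also shows that in case (M5) the image of $\varphi$ spans $\PP^3$.

\emph{Step 3: case (M5).} The map $\varphi$ is given by a subspace $U^*\subset H^0(D)$ without fixed components. We have $V(Y)=\wedge^2(\varphi(p)^\perp)\cong U/\varphi(p)$, and $\psi_Y$ is $\varphi$ followed by projection from $\varphi(p)$. The fibre of $\varphi$ through $p$ is finite, so the net $\varphi(p)^\perp\subset U^*$ has no fixed components. Hence this net is $\mathfrak n(Y)$.

The point $p$ is a base point of $\mathfrak n(Y)$. Some member is smooth at $p$, since $\varphi$ is an immersion there. By symmetry, both statements hold at every point of $Y$. Counting gives
\[
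h^0(D)\ge(k-1)+3=k+2 .
\]
Also, for each $z\in Z'$ there is $u_z\in U^*$ vanishing to order exactly one at $z$.

The image of $\wedge^3W\to H^0(\det E)$ is spanned by the Pl\"ucker coordinates of the map $x\mapsto W_x$. This map is the composite of $\varphi$ with
\[
\PP(U)\to\operatorname{Gr}(3,\wedge^2U^*),\qquad\ell\mapsto\wedge^2(\ell^\perp).
\]
The Pl\"ucker coordinates of the latter map are quadrics, and by $SL(U)$-equivariance they span $S^2U^*$. Therefore the image of $\wedge^3W$ is $\beta\cdot(U^*)^2$ for a nonzero rational section $\beta$ of $B=\det E-2D$. Since $U^*$ has no fixed components, $\beta$ is regular.

All elements of $W$ vanish at $z\in Z'$, so $\beta u_z^2$ vanishes to order at least three at $z$. Hence $\beta(z)=0$. Counting gives $h^0(B)\ge|Z'|+1=k-1$. This contradicts (d).

\emph{Step 4: case (M6).} Here $V(Y)=\varphi(p)\cdot U\cong U$ and $s_Z=\varphi(p)\varphi(q)$, so $\psi_Y$ is identified with $\varphi$. Thus $\mathfrak n(Y)$ is independent of $p$. By symmetry and constancy, it is one fixed net $U^*\subset H^0(D)$ for all generic $Y$. This net defines the dominant map $\varphi:S\dashrightarrow\PP^2$.

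Consider the rational map $S^k\dashrightarrow\PP(V)$ given by $Z\mapsto[s_Z]$. Since $H^1(\OO_S)=0$, we have $\Pic(S^k)=(\Pic S)^k$. So the map is given by a nonzero tensor
\[
\sigma\in V\otimes H^0(D_1)\otimes\dots\otimes H^0(D_k)
\]
whose zero locus in $S^k$ has codimension at least two. Fix generic values of all variables except the $i$th. The zero locus meets the resulting copy of $S$ in a finite set, so the coordinates of $\sigma$ on that copy span our fixed net. Hence $D_i=D$, and $\sigma\in V\otimes(U^*)^{\otimes k}$.

In other words, $\sigma:U^k\to V$ is a nonzero multilinear map such that
\[
\sigma(\varphi(p_1),\dots,\varphi(p_k))\ \text{ vanishes at }p_1,\dots,p_k .
\]
By continuity this holds for all points $p_i$ at which $\varphi$ is defined.

Take the $p_i$ general on a general plane section $C$. By (c), the displayed section vanishes on $C$. The curve $C$ passes through three general points of $S$, so $\varphi(C)$ spans $U$. By multilinearity, every section in the image of $\sigma$ vanishes on $C$. Since $C$ is general, $\sigma=0$. This last contradiction proves the proposition.
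\end{proof}

\section{Proof of Theorem \ref{A}}\label{s:A}

Let $S\subset\PP^3$ be smooth of degree $d\ge3$. Put
\[
h_e(j)=\sum_{t=1}^{j+1}\min(e,t),\qquad h=h_d .
\]
For $e\geq1$, this is the Hilbert function of a plane curve of degree $e$. In particular $h(j)=H_S(j)-H_S(j-1)$.

\begin{lemma}\label{noether}
Let $D$ be a line bundle on $S$ with $D\cdot H\le jd-e$, where $j\ge0$ and $0\le e\le d$. Then $h^0(D)\le H_S(j)-h_e(j)$. In particular, $h^0(D)\ge2$ implies $D\cdot H\ge d-1$.
\end{lemma}

\begin{proof}
Let $C$ be a smooth plane section. For $l\ge0$, a line bundle on $C$ of degree at most $ld-e$ has at most $h(l)-\min(e,l+1)$ independent sections. This is Max Noether's theorem \cite[Theorem 2.1]{Ha} in degrees up to $d(d-3)$, and Riemann--Roch in higher degrees. Now sum these bounds in
\[
h^0(D)\le\sum_{l=0}^jh^0\bigl((D-(j-l)H)|_C\bigr).
\]
The last assertion is the case $j=1$, $e=2$.
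\end{proof}

Since $\gamma\ge4$, we have $m\ge2$. By Lemma~\ref{koszul}, we must show that $V=V_{i,m}$ interpolates. This is automatic for $i=0,3$. So let $i\in\{1,2\}$ and $E=\wedge^iM(m)$. This bundle has rank three and determinant $(3m-i)H$.

The ring $A=R/I_S$ has a single relation, of degree $d$, and no higher syzygies. Its Koszul complex therefore gives $v=\dim V=v_i-\varepsilon$. Here $v_i$ is as in Theorem~\ref{A}, and $\varepsilon=1$ if $(i,m)=(1,d-1)$ and $\varepsilon=0$ otherwise. Write $v_i=3H_S(m)-w_i(m)$. Then
\begin{align*}
w_1(m)&=h(m+1)=1+\sum_{t=1}^{m+1}\min(d,t+1),\\
w_2(m)&=2h(m)+\min(d,m+1)=\sum_{t=1}^{m+1}\bigl(2\min(d,t)+[t\le d]\bigr),
\end{align*}
where $[t\le d]$ is $1$ if $t\le d$ and $0$ otherwise.

\begin{lemma}\label{arith}
If $3e\ge id$, then $3h_e(j)\ge w_i(j)$ for all $j\ge0$. If $3e\ge id+2$ and $m\ge3$, then $3h_e(m)\ge w_i(m)+\varepsilon+4$.
\end{lemma}

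\begin{proof}
We compare $3h_e=\sum_t\min(3e,3t)$ with $w_i$ term by term.

Let $i=1$. The difference at $t=1$ is $1$, which cancels the constant in $w_1$. For $t\ge2$ the difference is nonnegative, and it is at least $2$ if $3e\ge d+2$. In the latter case the total is at least $2m\ge6$.

Let $i=2$ and $3e\ge2d$. The difference is $0$ at $t=1$, at least $1$ for $2\le t<d$, at least $-1$ at $t=d$, and nonnegative for $t>d$. As $d\ge3$, every partial sum is nonnegative. If $3e\ge2d+2$, the difference is at least $1$ for all $t\ge2$. It is at least $2$ at $t=3$ if $d\ge4$, and at $t=4$ if $d=3$. So the total is at least $4$ for $m\ge3$.
\end{proof}

Apply Lemmas~\ref{noether} and~\ref{arith} with $e=\lceil id/3\rceil$ and with $e=\lceil(id+2)/3\rceil$, both of which are at most $d$. For every line bundle $D$ on $S$ we obtain
\begin{align}
3D\cdot H\le(3m-i)d\quad&\Longrightarrow\quad3h^0(D)\le v+1,\label{first}\\
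3D\cdot H\le(3m-i)d-2,\ \ m\ge3\quad&\Longrightarrow\quad3h^0(D)\le v-4.\label{second}
\end{align}
We now check the hypotheses of Proposition~\ref{three}.

\emph{Condition (a).} A nonzero map $L\to E\subset\wedge^iR_1\otimes\OO_S(m)$ has its components in $H^0(mH-L)$. They are not all proportional, since otherwise $\wedge^iM$ would have a constant section, contrary to \eqref{nosec}. By Lemma~\ref{noether}, $(mH-L)\cdot H\ge d-1\ge id/3$. So \eqref{first} gives $3h^0(L)\le v+1$.

\emph{Condition (b).} We have $V=A_{m-1}\cdot V_{i,1}$, and $V_{i,1}$ generates $\wedge^iM(1)$. Let $L$ be a torsion-free rank one quotient of $\wedge^iM(1)$. Then $L\not\cong\OO_S$, because $(\wedge^iM(1))^*\cong\wedge^{3-i}M$ has no sections. So the image of $V_{i,1}$ in $H^0(L)$ contains two independent sections $g,g'$.

Let $D$ be the moving part of the pencil they span, so that $D\cdot H\ge d-1$. The kernel of $(g,g'):A_{m-1}^{\oplus2}\to H^0(L(m-1))$ is $H^0((m-1)H-D)$. By Lemma~\ref{noether}, the image of $V$ has dimension
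\[
\delta\ge H_S(m-1)+h_{d-1}(m-1).
\]
Lemma~\ref{arith}, with $e=d-1$ and the function $w_2$, now gives
\[
3\delta\ge3H_S(m-1)+2h(m-1)+\min(d,m).
\]
On the other hand,
\begin{equation}\label{vs}
\begin{aligned}
v_1&=3H_S(m-1)+2h(m-1)+2\min(d,m+1)-\min(d,m+2),\\
v_2&=3H_S(m-1)+h(m-1).
\end{aligned}
\end{equation}
Hence $3\delta\ge v-1$.

\emph{Condition (c), for $m\ge3$.} Suppose $v=3k$. By \eqref{vs},
\[
k\ge H_S(m-1)=h(m-1)+H_S(m-2)\ge h(m-1)+m+1\ge h(m)=h^0(\OO_C(m)).
\]
So no nonzero section of $\OO_C(m)$ vanishes at $k$ general points of $C$. The same then holds for $E|_C\subset\wedge^iR_1\otimes\OO_C(m)$.

\emph{Condition (d), for $m\ge3$.} Suppose $v=3k$, $(3m-i)H=2D+B$ and $h^0(D)\ge k+2$. By \eqref{first}, $3D\cdot H\ge(3m-i)d+1$. Therefore $3B\cdot H\le(3m-i)d-2$, and \eqref{second} gives $h^0(B)\le k-2$.

Thus $V$ interpolates for $m\ge3$. If $m=2$ and $i=1$, then $v=20$ is not divisible by three, so (a) and (b) suffice. If $m=2$ and $i=2$, then $E=T_{\PP^3}|_S$ and $V=H^0(T_{\PP^3})$ has dimension $15$. Five general points of $S$ form a projective frame, so no nonzero vector field vanishes at all of them. Hence $V$ interpolates in this case too.

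The displayed resolution follows from Lemma~\ref{koszul}, since $\dim V_{0,m}=H_S(m)$, $\dim V_{3,m}=H_S(m-1)$, and $\varepsilon=0$ for $m\ge d$. Theorem~\ref{A} is proved. \qed

\end{document}
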